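\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\DD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\be}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sg}{sg}
\DeclareMathOperator{\Area}{Area}

\begin{document}

\title[Optimal error in the curve-shortening limit]{Zero-temperature 2D Ising dynamics and curve-shortening flow: arbitrary initial conditions and the optimal error}
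\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the zero-temperature heat bath dynamics of the nearest-neighbor Ising model on $\Z^2$. Lacoin, Simenhaus and Toninelli proved that a large droplet with regular boundary follows an anisotropic curve-shortening flow in the diffusive limit.

We remove every assumption on the initial configuration and determine the order of the error. Up to time $T$, in any window of polynomial size, the set of ``$-$'' spins lies with high probability between the level-set evolutions of its initial erosion and dilation by $CT^{1/4}\sqrt{\log T}$. This order is optimal, logarithm included. As consequences, the scaling limit holds for every Jordan domain whose boundary has zero area, and a Lipschitz droplet of size $L$ disappears at half its area, up to an error $O(L^{3/2}\sqrt{\log L})$.
\end{abstract}

\maketitle
\tableofcontents

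\section{Introduction}

In a ferromagnet evolving by single spin flips, the walls between the two phases are expected to move with a normal velocity proportional to their curvature \cite{Lif}. For the planar Ising model at zero temperature, Spohn \cite{Spohn} identified the coefficient, which depends on the orientation of the wall. Partial confirmations were obtained for a modified dynamics \cite{CSS} and for the initial drift \cite{CL}, and a droplet of size $L$ was shown to live for a time of order $L^2$ \cite{FSS,CMST}.

The scaling limit itself is due to Lacoin, Simenhaus and Toninelli. They treated convex droplets with positive Lipschitz curvature in \cite{LST1}, and droplets bounded by a $C^\infty$ Jordan curve with finitely many inflection points in \cite{LST2}. Related work concerns magnetic fields \cite{Lac}, large deviations for a contour dynamics \cite{Dag}, and mixing at positive temperature \cite{GG}.

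The theorems of \cite{LST1,LST2} are laws of large numbers around a fixed regular curve. They give no rate, and their proofs depend on curvature bounds for that curve. Our main result, Theorem \ref{th:main}, is an estimate that holds uniformly over \emph{all} configurations on $\Z^2$. The interface may have any length and any topology. Up to time $T$, the randomness of the dynamics has no more effect than moving the initial interface by $CT^{1/4}\sqrt{\log T}$. Theorem \ref{th:opt} shows that this order cannot be lowered.

The error has to be measured on the initial condition, because the flow is unstable when two pieces of interface almost touch (see the examples in \cite[Section 2]{LST2}). We therefore use the level-set formulation \cite{CGG,ES}, which has served to prove qualitative limits for other particle systems \cite{KS,BS,HL}.

The proof has two independent ingredients. The first is a sub-Gaussian bound for the two-species zero-range process that describes an interface which is a graph \cite{Spohn,LST1}. We allow any number of local extrema. We trap the process locally between two stationary ones, which is a quantitative form of the ordering argument of Rezakhanlou \cite{Rez}. We then use the $L^2$ identity of \cite[Appendix A]{Spohn} and \cite[Appendix A]{LST1} to control the nonlinear part of the current.

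The second ingredient is deterministic. If the distance between two level curves has hardly increased during a time $\tau$, then some curve between them is a flat graph at scale $\sqrt\tau$. Harnack inequalities for the linearized flow and for swept area appear in \cite{Lauer} and \cite{ST}. Our argument uses the doubling of variables of Kruzhkov \cite{Kru} and, as in \cite{Savin}, needs uniform ellipticity only for small gradients.

The two are combined by induction on the time scale. Where level curves separate, the error made at the previous scale is absorbed. Where they do not, the interface is flat and the zero-range estimate applies.

The cutoff window for a fixed convex droplet is conjectured in \cite{LST1} to be $O(L^{3/2})$. We obtain this up to a factor $\sqrt{\log L}$, which we do not remove in that special case.

\section{Model and results}

\subsection{The dynamics and the level-set flow}
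Each site $X\in\Z^2$ carries a spin $\sigma_X=\pm1$ and is updated at rate one. An update gives it the majority sign of its four neighbors, ties being decided by a fair coin. We call $X$ a \emph{minus site} when $\sigma_X=-1$.

In the limiting flow, the velocity at a point with unit normal $\nu$ is the curvature times
\[
a(\nu)=\frac1{2(|\nu_1|+|\nu_2|)^2}\in\Big[\frac14,\frac12\Big].
\]
The equation stating that all level curves of $u$ move in this way is
\begin{equation}\label{eq:LS}
u_t=\frac{u_y^2u_{xx}-2u_xu_yu_{xy}+u_x^2u_{yy}}{2(|u_x|+|u_y|)^2},\qquad u(\cdot,0)=u_0 .
\end{equation}
For bounded uniformly continuous $u_0$ it has a unique bounded viscosity solution \cite{CGG,Giga}.

\subsection{Results}

\begin{theorem}\label{th:main}
For every $p\ge1$ there is $C$ such that the following holds for all $T\ge C$. Let $\sigma(0)\in\{-1,1\}^{\Z^2}$ be arbitrary. Let $u_0$ be bounded and $1$-Lipschitz, with $\sigma_X(0)u_0(X)\ge0$ for all $X\in\Z^2$. Then, with probability at least $1-T^{-p}$,
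\[
\sigma_X(t)\,u(X,t)\ge-C\,T^{1/4}\sqrt{\log T}\qquad\text{for all }t\le T\text{ and }|X|\le T^p .
\]
\end{theorem}

\begin{theorem}\label{th:opt}
There is $c>0$ such that for each $T$ one can choose $\sigma(0)$ and $u_0$ as above so that, with probability tending to one as $T\to\infty$,
\[
\min_{|X|\le\sqrt T}\sigma_X(T)\,u(X,T)\le-c\,T^{1/4}\sqrt{\log T}.
\]
\end{theorem}

We now return to the setting of \cite{LST1}. Let $\DD$ be \emph{any} non-empty subset of $[-1,1]^2$, and let the initial minus sites be those of $L\DD$. Let $\mathcal A_L(t)$ be the union of the unit squares centered at the minus sites at time $t$, and let $\tau_+$ be the time at which it becomes empty. Take
\[
u_0=\min\big(1,\dist(\cdot,\DD)\big)-\dist(\cdot,\DD^c).
\]
For an open set $O$, let $S(O)$ be the supremum of the areas enclosed by smooth Jordan curves contained in $O$, with $S(\emptyset)=0$.

\begin{corollary}\label{cor}
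For every $p$ there is $C$, independent of $\DD$, such that for $L\ge C$ and $\delta=C\sqrt{(\log L)/L}$, with probability at least $1-L^{-p}$,
\begin{gather}
\{u(\cdot,t)<-\delta\}\subset\tfrac1L\mathcal A_L(L^2t)\subset\{u(\cdot,t)\le\delta\}\quad\text{for all }t\ge0,\label{eq:sand}\\
S(\{u_0<-\delta\})\le 2\tau_+/L^2\le S(\{u_0<2\delta\}).\label{eq:life}
\end{gather}
In particular:
\begin{itemize}
\item[(i)] If $\DD$ is a Jordan domain and $\partial\DD$ has zero area, then in probability
\[
\sup_{t\ge0}\Area\Big(\tfrac1L\mathcal A_L(L^2t)\,\triangle\,\{u(\cdot,t)<0\}\Big)\to0,\qquad \frac{\tau_+}{L^2}\to\frac{\Area(\DD)}2 .
\]
\item[(ii)] If $\DD$ is a Lipschitz Jordan domain, for instance any convex body, then with probability at least $1-L^{-p}$
\[
\big|\tau_+-\tfrac12L^2\Area(\DD)\big|\le C(\DD,p)\,L^{3/2}\sqrt{\log L}.
\]
\end{itemize}
\end{corollary}

\subsection{Graphical construction and analytic tools}
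From now on $c$ and $C$ denote positive absolute constants, unless a dependence is indicated. All initial conditions are run with the same Poisson clocks and coins, so that inclusion between sets of minus sites is preserved. Information travels along chains of successive rings. The probability that a chain of length $m$ reaches a given site by time $t$ is at most
\begin{equation}\label{eq:speed}
(4t)^m/m!\le e^{-m}\qquad(m\ge30t).
\end{equation}
We use three groups of standard facts.

\smallskip
\noindent\textbf{(F1)} \cite{CGG,Giga}. Solutions of \eqref{eq:LS} satisfy the comparison principle. They converge locally uniformly when $u_0$ and $a$ are approximated uniformly. A continuous function of a solution is a solution. If $u_0$ is constant outside a compact set, then $N(t)=\{u(\cdot,t)\ge\lambda\}$ depends only on $N(0)$, and its indicator function is a viscosity subsolution.

The Lipschitz constant is preserved, by translation invariance. Since $\sqrt{|X|^2+t}$ is a supersolution, $1$-Lipschitz solutions and their level sets satisfy
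\begin{equation}\label{eq:circ}
|u(X,t+h)-u(X,t)|\le\sqrt h,\qquad \dist(X,N(t))^2\le\dist(X,N(t+h))^2+h .
\end{equation}

\noindent\textbf{(F2)} \cite{Oaks,CZ,Giga}. Replace $a$ by a smooth even function with values in $[\frac14,\frac12]$. A smooth Jordan curve then stays smooth and embedded, and depends smoothly on its initial position, until it shrinks to a point. The enclosed area decreases at rate $\int_{S^1}a$. (For the original $a$ this integral is $2$.) If $u_0$ is smooth and constant outside a compact set, and $\lambda$ is a regular value, then $\{u(\cdot,t)=\lambda\}$ is the union of the evolutions of the curves forming $\{u_0=\lambda\}$.

\smallskip
\noindent\textbf{(F3)} For a graph $y=v(x,t)$ the flow reads
\begin{equation}\label{eq:graph}
v_t=\alpha(v_x)v_{xx},\qquad \alpha(q)=\frac1{2(1+|q|)^2}.
\end{equation}
When solving \eqref{eq:graph} we replace $\alpha(q)$ by $\alpha(\min(|q|,3))\ge1/32$, which changes nothing for the slopes that occur. Comparison holds for viscosity sub- and supersolutions, and the Dirichlet problem with continuous data is solvable between two smooth lateral boundaries \cite{CIL,Lieb}. Viscosity inequalities remain valid for test functions touching only from the past, so comparison includes the final time.

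Write $Q_r(x_0,t_0)=\{|x-x_0|\le r,\ t_0-r^2\le t\le t_0\}$. If $v$ is a solution and $v-qx$ has oscillation at most $\theta r$ on $Q_r$, with $\theta\le1$, then on $Q_{r/2}$
\begin{equation}\label{eq:int}
|v_x-q|+r|v_{xx}|+r^2\big(|v_{xxx}|+|v_{xt}|\big)\le C\theta .
\end{equation}
Here and below, bounds on the last two derivatives mean Lipschitz bounds. Only the Lipschitz regularity of $\alpha$ is needed for \eqref{eq:int}. Indeed, for smooth $\alpha$ the gradient bound is in \cite{Kru}. Then $v_x$ solves an equation in divergence form and is H\"older continuous by Nash's theorem. Schauder estimates therefore apply to $\omega=\int_0^{v_x}\alpha$, which solves $\omega_t=\alpha(v_x)\omega_{xx}$. One concludes by approximation.

\section{Local interface dynamics}

\subsection{A zero-range process with reservoirs}\label{sec:zr}
Put $j(q)=q/(1+|q|)$, so that $j'=2\alpha$. Let $V$ be a $C^{2,1}$ function on $[0,n]\times[0,n^2]$ and let $q=V_x$. We define a process of integer heights $h_1,\dots,h_n$, with gradients $\eta_i=h_{i+1}-h_i$ on the bonds $1\le i\le n-1$. Each of the moves
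\begin{equation}\label{eq:moves}
h_i\to h_i+s_i\quad(1\le i\le n),\qquad h_{i+1}\to h_{i+1}-s_i\quad(0\le i\le n-1)
\end{equation}
occurs at rate $1/2$, and is called a move at bond $i$. For $1\le i\le n-1$ we take $s_i=\sg(\eta_i)$, with $\sg(0)=0$. For $i\in\{0,n\}$ we draw a fresh uniform variable $\mathsf U\in[0,1]$ at each move and take $s_i=\sg(q)\mathbf 1_{\{\mathsf U\le|j(q)|\}}$, where $q=q(i,t)$.

Initially $h_1=\lfloor V(\frac12,0)\rfloor$ and the $\eta_i$ are independent. The variable $\eta_i$ is $\sg(q(i,0))$ times a geometric variable on $\{0,1,\dots\}$ with mean $|q(i,0)|$.

\begin{theorem}\label{th:zr}
There are $\eps_0,c>0$ such that the following holds for large $n$ and $\sqrt n\le M\le n^{0.501}$. Suppose that
\[
|q|\le2,\qquad n|q_x|+n^2\big(|q_{xx}|+|q_t|\big)\le\eps_0,\qquad |V_t-\alpha(q)q_x|\le\eps_0M/n^2 .
\]
Then
\[
\PP\Big(\max_{x,\ t\le n^2}|h_x(t)-V(x-\tfrac12,t)|>M\Big)\le n^4e^{-cM^2/n}+e^{-n^c}.
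\]
\end{theorem}

\subsection{Comparison with the spin dynamics}
The subgraph of $h$ does not dominate the minus sites, because the spin dynamics can close a trench of width one. This is repaired by placing the columns of spins on the \emph{bonds}. Set
\[
\underline h_i=\min(h_i,h_{i+1}),\qquad \mathsf G=\{(i,y)\in\Z^2:\ 1\le i\le n-1,\ y\le\underline h_i\}.
\]

\begin{lemma}\label{lem:dom}
Consider the spin dynamics in the columns $2,\dots,n-2$, with prescribed time-dependent spins in the columns $1$ and $n-1$. It can be coupled with $h$ so that, if its minus sites lie in $\mathsf G$ initially, they remain in $\mathsf G$ for as long as those of the two boundary columns do.
\end{lemma}

\begin{proof}
Assume that the inclusion holds. Two kinds of transition could break it.

First, a site $(i,y)\notin\mathsf G$ could become minus. Its horizontal neighbors are not both in $\mathsf G$, since this would force $h_i,h_{i+1}\ge y$. So the flip requires $y=\underline h_i+1$ and one horizontal neighbor in $\mathsf G$, and its rate is $1/2$. In that case $\eta_i\ne0$. We couple the flip with the move that raises the lower end of bond $i$, which adds $(i,y)$ to $\mathsf G$.

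Second, a move could lower the higher end of a bond $i$, say $h_{i+1}=y>h_i$. This changes $\mathsf G$ only if $h_{i+2}\ge y$. It then removes the single site $(i+1,y)$, whose upper and left neighbors are outside $\mathsf G$. Thus a top site is removed at rate at most $1/2$ for each horizontal neighbor outside $\mathsf G$. A minus spin at that site flips at least at this total rate, so the removal can be coupled with a flip.
\end{proof}

Let $b$ be a function on $Q=Q_n(x_0,t_0)$, where $x_0\in\Z$ and $t_0\ge n^2$. We say that \emph{$b$ is touched in $Q$} if there is $s_*\in(t_0-1,t_0]$ with the following two properties. The band $\{b\le y\le b+10\}$ over $Q$ contains no minus site before time $s_*$. At time $s_*$ there is a minus site $(x_0,y)$ with $b\le y\le b+5$.

\begin{proposition}\label{prop:touch}
There are $\eps_1,\beta>0$ with the following property. Let $1\le A\le n^\beta$ and $An^{-3/2}\le\mu\le1/n$. Suppose that on $Q$
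\[
|b_x|\le\tfrac32,\qquad n|b_{xx}|+n^2\big(|b_{xxx}|+|b_{xt}|\big)\le\eps_1,\qquad |b_t-\alpha(b_x)b_{xx}-\mu|\le\eps_1\mu .
\]
Then $b$ is touched in $Q$ with probability at most $Cn^4e^{-cA^2}$.
\end{proposition}

\begin{proof}
We may assume that $A$ is large, and we shift coordinates so that $(x_0,t_0)=(0,0)$. Let $m$ be the largest even integer with $\mu m^{3/2}\le A$. Then $n^{2/3}-2\le m\le n$.

Let $\sigma^*$ be the spin dynamics on the columns $|x|\le m/2-1$ during $[-m^2,0]$, with initial and boundary spins that are minus exactly below $b$. Suppose that $b$ is touched. Up to time $s_*$, the minus neighbors of a site with $y\le b+5$ lie below $b$ whenever that site is updated. By induction on the updates, every minus site with $y\le b+5$ is minus for $\sigma^*$. Hence $\sigma^*$ has a minus site $(0,y)$ with $y\ge b$ at some time in $(-1,0]$.

On $|x|\le m/2$, $-m^2\le t\le0$, put
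\[
V=b+\mu\Big(\frac{x^2}2-(1-\alpha_0)t-\frac{m^2}{16}\Big),\qquad \alpha_0=\alpha(b_x(0,0)),\qquad M=\frac{\mu m^2}{40}.
\]
Then $M$ is of order $A\sqrt m$, and $|V_t-\alpha(V_x)V_{xx}|\le C(\eps_1+\mu m)\mu$. So Theorem \ref{th:zr} applies if $\eps_1$ and $\beta$ are small. We have $V\ge b+2M$ at the initial time and on the boundary columns, while $V\le b-2M$ at $x=0$ for $t\ge-1$. If $h$ stays within $M$ of $V$, then $\underline h$ stays within $M+1$ of $V$, and Lemma \ref{lem:dom} excludes the minus site found above.
\end{proof}

\subsection{Level curves that do not separate are flat}
Given a slope $q_0$, call a function $v$ \emph{$\theta$-flat} if
\[
|v(x,s)-v(x',s')-q_0(x-x')|\le\theta\big(|x-x'|+\sqrt{|s-s'|}\big).
\]

\begin{theorem}\label{th:flat}
For every $\theta\in(0,1)$ there is $c_\theta>0$ with the following property. Let $u$ solve \eqref{eq:LS} on $[t-8\tau,t]$, with an initial datum that is $1$-Lipschitz and constant outside a compact set. Let $\nu$ be a unit vector with $\nu_2\ge|\nu_1|$, and let $q_0=-\nu_1/\nu_2$. Suppose that
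\[
u(Z,t)-u(Z+r\nu,t)\ge(1-c_\theta)r
\]
for some $Z\in\R^2$ and $r>0$. Then there are a point $P\in[Z,Z+r\nu]$ and a $\theta$-flat solution $v$ of \eqref{eq:graph} on $\{t-4\tau\le s\le t,\ |x|\le12\sqrt{t-s}\}$ such that $v(0,t)=0$ and
\[
u\big(P+(x,v(x,s)),s\big)=u(P,t).
\]
\end{theorem}

No relation between $r$ and $\tau$ is assumed. The domain narrows as $s\to t$ because the curve may be one side of a thin finger whose tip arrives just after time $t$.

\subsection{Organization of the paper}
Section \ref{sec:main} deduces Theorem \ref{th:main} from Proposition \ref{prop:touch} and Theorem \ref{th:flat}. Theorems \ref{th:flat} and \ref{th:zr} are proved in Sections \ref{sec:flat} and \ref{sec:zrproof}. Section \ref{sec:last} contains the proofs of Corollary \ref{cor} and Theorem \ref{th:opt}.

\section{Proof of Theorem \ref{th:main}: induction on the time scale}\label{sec:main}

\subsection{Reduction to a recursive inequality}
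Fix a large integer $L$ and let $\Lambda=[-L,L]^2$. If all minus sites are initially in $\Lambda$, they stay there. For $T\le L$ and $p\ge1$, let $\cE(T,p)$ be the smallest $r\ge0$ such that
\[
\PP\big(u(X,t)>r\text{ for some }t\le T\text{ and some site }X\text{ that is minus at time }t\big)\le L^{-p}
\]
whenever the initial minus sites lie in $\Lambda$ and $u_0$ is bounded, $1$-Lipschitz and non-positive on them. Put $A=A(p)=C_*\sqrt{p\log L}$, where $C_*$ is a large absolute constant.

\begin{proposition}\label{prop:rec}
There are absolute constants $C_0,\beta_0,k_0\ge1$ such that:
\begin{itemize}
\item[(a)] if $T\ge C_0A^{\beta_0}$, then $\cE(T,p)\le C_0(AT)^{2/5}$;
\item[(b)] if $k\ge k_0$ and $T\ge C(k)A^{\beta_0}$, then
\[
\cE(T,p)\le C_0\,\cE(T/k,p+2)+C_0k^{3/4}AT^{1/4}.
\]
\end{itemize}
\end{proposition}

The point of (b) is that $k$ consecutive time intervals cost only $C_0$ times the error of one, where $C_0$ does not depend on $k$.

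\begin{proof}[Proof of Theorem \ref{th:main} assuming Proposition \ref{prop:rec}]
By spin-flip symmetry it suffices to bound $u$ at minus sites. Take $L=\lceil T^{p+1}\rceil$ and turn all spins outside $\Lambda$ to plus. By \eqref{eq:speed}, this affects the window $|X|\le T^p$ before time $T$ with probability $o(T^{-p})$.

Fix $k\ge\max(k_0,(2C_0)^8)$. Let $T_i=Tk^{-i}$ and $p_i=p+2i$, and let $I$ be the first index with $T_I\le T^{1/4}$. For large $T$ we have $C_0^I\le T^{1/8}$, and $A(p_i)\le C(p)\log T$ for $i\le I$. Applying (b) $I$ times and then (a) gives
\[
\cE(T,p)\le C_0k^{3/4}T^{1/4}\sum_{i<I}2^{-i}A(p_i)+C_0T^{1/8}\big(A(p_I)T^{1/4}\big)^{2/5}\le C(p)\,T^{1/4}\sqrt{\log T}.\qedhere
\]
\end{proof}

\subsection{Discs of plus spins}

\begin{lemma}\label{lem:disc}
Let $R$ be large and $1\le A\le R^c$. Suppose that the disc $B(Y,R)$ contains no minus site at time $0$. With probability at least $1-R^Ce^{-cA^2}$, for every $h\le R^2/8$ the disc $B(Y,R-2R^{3/7}-3h/R)$ contains none at time $h$.
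\end{lemma}

\begin{proof}
We prove this for the larger radius $r(h)=R-R^{3/7}-2h/R-h^{3/10}\ge R/2$. Times $h\le R^{1/10}$ are covered by \eqref{eq:speed}.

Suppose that a minus site first lies in the closed disc at a later time $h$. It is then within distance $1$ of the circle. After a lattice symmetry, the nearby arc is the graph of a function $b$ with $|b_x|\le3/2$, and the disc lies above it. Thus $b$ is touched in a cylinder of size $n=\lfloor c\sqrt{\lceil h\rceil}\rfloor$. On this cylinder
\[
b_t-\alpha(b_x)b_{xx}=\Big(\frac2R+\frac3{10}h^{-7/10}-\frac a{r(h)}\Big)\sqrt{1+b_x^2},
\]
which is of order $R^{-1}+h^{-7/10}$ because $a/r\le1/R$. If $c$ is small, this quantity is constant up to a factor $1\pm\eps_1$ and lies in $[An^{-3/2},1/n]$, and the derivative bounds of Proposition \ref{prop:touch} hold. A union bound over the site and over $\lceil h\rceil$ concludes the proof.
\end{proof}

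\subsection{The first contact}
We prove (a) and (b) together, (a) being available when we treat (b). We fix a small absolute constant $\theta$, and then a large constant $C_1$ depending on $\theta$. The constants called $C$ below do not depend on $\theta$ or $C_1$. Set
\[
\begin{array}{lll}
d=C_1(AT)^{2/5},&\tau=\theta^2d^2&\text{in case (a)},\\[2pt]
d=C_1(\cE+k^{3/4}AT^{1/4}),\quad&\tau=T/(8k)\quad&\text{in case (b)},
\end{array}
\]
where $\cE=\cE(T/k,p+2)$ and $k\ge k_0=\theta^{-2}$. Put $\ell=\theta d$ and $\omega=d^{4/9}$. The lower bound on $T$ makes $d$ large and $A$ smaller than any prescribed power of $d$. In both cases
\begin{equation}\label{eq:par}
T^{1/4}\le d\le T^{0.45},\qquad \ell^2\le\tau\le\theta^2T,\qquad d\,\tau^{3/4}\ge C_2AT,
\end{equation}
where $C_2$ is as large as we wish when $C_1$ is large. In case (b) the upper bound on $d$ comes from (a).

We shall show that $\cE(T,p)\le4d$. By (F1) it suffices to take for $u_0$ the distance to the initial minus sites, truncated at $4d$, and to show that no minus site enters $N(s)=\{u(\cdot,s)\ge4d\}$. Define
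\[
d(s)=d\Big(2-\frac s{2T}\Big),\qquad t_*=\min\{s:\ \dist(X,N(s))\le d(s)\text{ for some minus site }X\}.
\]
Our goal is $\PP(t_*\le T)\le L^{-p}$.

Let $\cG$ be the event on which the following hold, the last two being required only in case (b).
\begin{itemize}
\item[(G1)] The conclusion of Lemma \ref{lem:disc} holds for every disc with center in $\Z^2\cap[-2L,2L]^2$ and integer radius in $[d/2,2d]$, from every integer time in $[0,T]$ at which it contains no minus site.
\item[(G2)] Up to time $8\tau$, we have $u\le\cE$ at all minus sites.
\item[(G3)] For each integer $t\in(8\tau,T+1]$, let $u^t$ be the solution started at time $t-8\tau$ from $\dist(\cdot,N(t-8\tau))$. If $t_*>t-8\tau$, then $u^t\ge d(t)-\cE$ at all minus sites during $[t-8\tau,t]$.
\end{itemize}
For (G3), apply the Markov property and the definition of $\cE$ to the solution $d(t)-u^t$. Altogether $\PP(\cG^c)\le L^{-p}/2$.

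On $\cG$ we have $t_*>8\tau$. In case (b) this follows from (G2). In case (a), a site within $2d$ of $N(s)$, with $s\le8\tau$, is by \eqref{eq:circ} more than $d$ away from the initial minus sites, so (G1) keeps it plus.

Next we claim that on $\cG$, if $Z$ is minus at a time $s\le\min(t_*,T)$, then
\begin{equation}\label{eq:lag}
\dist(Z,N(s'))\ge d(s)-\omega-4|s-s'|/d\qquad\text{whenever }s,s'\ge1,\ |s-s'|\le d^2/100 .
\end{equation}
Indeed, let $Y\in N(s')$ and let $s_1$ be the largest integer smaller than $\min(s,s')$. Since $s_1<t_*$, \eqref{eq:circ} shows that $B(Y,d(s)-(s'-s_1)/d)$ contains no minus site at time $s_1$. Round its center and radius and apply (G1).

Fix $X\in\Lambda$ and an integer $t\in(8\tau,T+1]$. Let $E$ be the event that $\cG$ holds, that $t-1<t_*\le\min(t,T)$, and that the contact defining $t_*$ takes place at $X$. It suffices to prove
\begin{equation}\label{eq:goal}
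\PP(E)\le L^Ce^{-cA^2}.
\end{equation}
We may assume that $E$ is non-empty. All the functions constructed below are deterministic.

Take $X$ as the origin, and let $Y$ be a nearest point of $N(t-1)$. By \eqref{eq:circ} and \eqref{eq:lag},
\begin{equation}\label{eq:Y}
d(t)-2\omega\le|Y|\le d(t)+1 .
\end{equation}
After a lattice symmetry, $\nu=Y/|Y|$ satisfies $\nu_2\ge|\nu_1|$. Put $q_0=-\nu_1/\nu_2$ and $N'(s)=N(s-1)-Y$, so that $0\in N'(t)$. With $\rho(s)=\sqrt{t-s+\ell^2}$, define the funnels
\[
\cF=\{t-\tau\le s\le t,\ |x|\le4\rho(s)\},\qquad \cF'=\{t-2\tau\le s\le t,\ |x|\le6\rho(s)\}.
\]

\subsection{A flat solution near the contact point}

\begin{lemma}\label{lem:chart}
There are an absolute constant $C_3\ge1$ and a $\theta$-flat solution $v$ of \eqref{eq:graph} on $\cF'$, with $|v(0,t)|\le\theta\ell$, such that for $(x,s)\in\cF'$:
\begin{itemize}
\item[(i)] $(x,y)\notin N'(s)$ if $C_3\theta\ell\le v(x,s)-y\le d/10$;
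\item[(ii)] on $E$, if $s\le t_*$ and $C_3\theta\ell\le y-v(x,s)\le d/10$, then $(x,y)$ is not a minus site at time $s$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $d/5\le r\le3d$ and $0\le z\le d/10$, and let $\xi\in\R^2$ satisfy $|\xi|\le C\ell$ and $|\xi\cdot\nu|\le C\theta\ell$. Expanding the square and using $\nu_2\ge1/\sqrt2$, we get
\begin{equation}\label{eq:ball}
|\xi+z\be_2-r\nu|\le r-z/5+C'\theta\ell .
\end{equation}

\emph{Case (a).} Take $v=q_0x$, and note that $|x|\le C\ell$ on $\cF'$. By \eqref{eq:lag} applied to the origin at time $t_*$, every $Z\in N'(s)$ satisfies $|Z+Y|\ge|Y|-C\theta\ell$. By \eqref{eq:lag} with $s'=t-1$, every minus site $Z$ at time $s\le t_*$ satisfies $|Z-Y|\ge|Y|-C\theta\ell$. Both claims follow from \eqref{eq:ball}, with $r=|Y|$ and $\xi=\mp(x,q_0x)$.

\emph{Case (b).} By (F1), $u^t(\cdot,s)$ vanishes on $N(s)$. From (G3), \eqref{eq:circ} and \eqref{eq:Y} we get $u^t(0,t)\ge|Y|-\cE-2$ and $u^t(Y,t)\le1$. Hence, for every $P\in[0,Y]$,
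\begin{equation}\label{eq:lin}
|Y-P|-\cE-2\le u^t(P,t)\le|Y-P|+1 .
\end{equation}
For $C_1$ large we have $\cE+3\le\min(\theta\ell,c_\theta d/4)$. So Theorem \ref{th:flat} applies to $u^t$ on the middle third of $[0,Y]$, and gives a point $P$ and a solution $v^0$. Set $v(x,s)=v^0(x,s-\ell^2)$.

Let $(x,s)\in\cF'$ and $s'\in\{s-1,s\}$. Choose $x'$ with $|x'|\le6\sqrt{t-s}$ and $|x-x'|\le6\ell$, and put $P'=(x',v^0(x',s'))$. By flatness, $\xi=(x,v(x,s))-P'$ is admissible in \eqref{eq:ball}. Also $u^t(P+P',s')=u^t(P,t)$. The Lipschitz bound, \eqref{eq:lin} and (G3) now give
\[
\begin{array}{ll}
|Z+Y-P-P'|\ge|Y-P|-\theta\ell\quad&\text{if }Z\in N'(s),\text{ taking }s'=s-1,\\[2pt]
|Z-P-P'|\ge|P|-\theta\ell&\text{if $Z$ is minus at time }s,\text{ taking }s'=s .
\end{array}
\]
Apply \eqref{eq:ball} with $r=|Y-P|$ and with $r=|P|$.
\end{proof}

\subsection{A supersolution above the minus sites}
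The function $v$ locates the interface only up to $C\theta\ell$. To recover the exact position, define on $\cF'$
\[
f(x,s)=\min\Big(v(x,s)+10C_3\theta\ell,\ \inf\{y\ge v(x,s)-d/10:\ (x,y)\in N'(s)\}\Big).
\]
By Lemma \ref{lem:chart}(i), $|f-v|\le10C_3\theta\ell$. Also $f$ is lower semicontinuous and $f(0,t)\le0$. Moreover $f$ is a supersolution of \eqref{eq:graph}. This is clear where the first term is the minimum. If $\varphi$ touches $f$ from below where the second term is the minimum, then $1+y-\varphi(x,s)$ touches the indicator of $N'$ locally from above, and (F1) applies.

Let $C_4=100C_3$. For $t-\tau\le s\le t$ and $|x|\le5\rho(s)$, set
\[
g(x,s)=\min\big\{f(x-\xi,s-h)+q_0\xi+C_4(\theta|\xi|+h/d):\ |\xi|\le\ell,\ 0\le h\le\ell^2\big\}.
\]
As a minimum of translates of $f$, the function $g$ is a supersolution. It satisfies $|g-v|\le C\theta\ell$ and $g(0,t)\le0$. Since $\ell^2/d=\theta\ell$, every minimizer has $|\xi|<\ell/2$ and $h<\ell^2/2$. Consequently $g-q_0x$ is $C_4\theta$-Lipschitz in $x$, and
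\begin{equation}\label{eq:up}
g(x,s)\le g(x,s_0)+C_4(s-s_0)/d\qquad(s_0\le s).
\end{equation}
In the other direction, for $(x_0,s_0)\in\cF$ and $s\ge s_0$, the function
\begin{equation}\label{eq:bar1}
g(x_0,s_0)+q_0(x-x_0)-C\theta\sqrt{(x-x_0)^2+s-s_0}
\end{equation}
is a subsolution. If $C$ is large, it lies below $g$ at time $s_0$, and also on $|x|=5\rho(s)$, where the square root is at least $c\ell$. Hence it lies below $g$ throughout. Together with \eqref{eq:up} and $|g-v|\le C\theta\ell$, this shows that $g$ is $C\theta$-flat on $\cF$.

\begin{lemma}\label{lem:excl}
On $E$, if $(x,s)\in\cF$ and $s\le t_*$, there is no minus site $(x,y)$ at time $s$ with
\[
g(x,s)+4\omega-\frac{(t-s)d}{4T}\le y\le v(x,s)+\frac d{10}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:chart}(ii) we may assume $y\le v+C_3\theta\ell$. Let $(\xi,h)$ be a minimizer for $g(x,s)$. Since $(t-s)d/T\le\theta\ell$, the truncation in $f$ cannot be active at $(x-\xi,s-h)$. So $Z=(x-\xi,f(x-\xi,s-h))$ satisfies $Z+Y\in N(s-h-1)$.

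Write $(x,y)=Z+\xi(1,q_0)+z\be_2$. Then
\[
C_4(\theta|\xi|+h/d)+4\omega-\frac{(t-s)d}{4T}\le z\le C\theta\ell .
\]
As $(1,q_0)$ is orthogonal to $\nu$, the distance from $(x,y)$ to $Z+Y$ is at most $|Y|-z\nu_2+(2\xi^2+z^2)/|Y|$. For $|z|\le C\theta\ell$, the derivative of this expression in $z$ lies in $[-2,-\frac12]$. So the distance is at most
\[
|Y|-\frac{C_4}2\Big(\theta|\xi|+\frac hd\Big)-2\omega+\frac{(t-s)d}{2T}+3\theta|\xi|<d(s)-\omega-\frac{4(h+1)}d .
\]
By \eqref{eq:lag}, the site is not minus.
\end{proof}

We next replace $g$ by an exact solution. Let $\bar g$ solve \eqref{eq:graph} in $\cF$, with data $g$ on the parabolic boundary. By comparison, $v-C\theta\ell\le\bar g\le g$. The distance to that boundary is measured by
\[
\varrho(x,s)=\min\big(4\rho(s)-|x|,\ \sqrt{s-t+\tau}\big).
\]

\begin{lemma}\label{lem:dir}
On $\cF$ we have $0\le g-\bar g\le C\theta\varrho$ and
\[
|\bar g_x-q_0|+\varrho|\bar g_{xx}|+\varrho^2\big(|\bar g_{xxx}|+|\bar g_{xs}|\big)\le C\theta .
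\]
\end{lemma}

\begin{proof}
The barrier \eqref{eq:bar1} with $s_0=t-\tau$ gives $g-\bar g\le C\theta\sqrt{s-t+\tau}$. We also know that $g-\bar g\le C\theta\ell$. It remains to treat points within distance $\ell$ of a lateral side, say the right one.

Let $x_0=4\rho(s_0)$, $z=(4\rho(s)-x)/\ell$ and $\phi(z)=e^{100}(1-e^{-100z})$. On the part of $\cF$ where $z\le1$ and $s_0-\ell^2\le s\le s_0$, consider
\[
g(x_0,s_0)+q_0(x-x_0)-C\theta\ell\big(\phi(z)+(s_0-s)/\ell^2\big).
\]
This is a subsolution, because $|4\rho'|\le2/\ell$ and $-\phi''/32\ge2\phi'+1$. Take $C$ large. By \eqref{eq:up} and the Lipschitz bound in $x$, the function lies below $g$. Where $z=1$ or $s=s_0-\ell^2$, it even lies below $\bar g$, since $g-\bar g\le C\theta\ell$. Hence it lies below $\bar g$ in the whole region. At $s=s_0$ this gives $g-\bar g\le C\theta(4\rho-x)$.

Since $g$ is $C\theta$-flat, $\bar g-q_0x$ oscillates by at most $C\theta\varrho$ on $Q_{c\varrho}(x,s)$. Now apply \eqref{eq:int}.
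\end{proof}

\subsection{The barrier: proof of \eqref{eq:goal}}
Let $m=1-x^2/(16\rho^2)$, so that $\rho m$ is comparable to $4\rho-|x|$. Define
\[
U=\rho^{1/2}\big(c_0\sqrt m-m\big)+(s-t+\tau)^{1/4}-\tau^{1/4}.
\]
With $\alpha_0=\alpha(q_0)\in[\frac18,\frac12]$, a direct computation gives
\[
U_s-\alpha_0U_{xx}=\rho^{-3/2}\Big[1-\frac{3m}4-\frac{\alpha_0}8+c_0\Big(\frac{m^{1/2}}4-\frac{m^{-1/2}}2+\frac{\alpha_0m^{-3/2}}{16}\Big)\Big]+\frac14(s-t+\tau)^{-3/4}.
\]
For a small absolute $c_0\le1/2$, this lies between $c\varrho^{-3/2}$ and $C\varrho^{-3/2}$. Also $|\partial_x^i\partial_s^{i'}U|\le C\varrho^{1/2-i-2i'}$ for $1\le i+i'\le3$.

Let $A'$ be a large absolute multiple of $A$, and take $C_2$ in \eqref{eq:par} so large that $d\tau^{3/4}\ge24A'T$. The barrier is
\[
b=\bar g+A'U+6\omega .
\]
It satisfies $|b-v|\le C\theta\ell$, and it has three further properties.

\emph{(1) Near the boundary.} If $\varrho\le\omega$, then $U\ge-C\sqrt\omega-6(t-s)\tau^{-3/4}$. By Lemma \ref{lem:dir}, it follows that $b\ge g+4\omega-(t-s)d/(4T)$ there.

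\emph{(2) At the tip.} For $s\in[t-1,t]$ we have $b(0,s)\le C\theta-\frac12A'\sqrt\ell+6\omega<0$.

\emph{(3) In the interior.} If $\varrho\ge\omega/4$, Lemma \ref{lem:dir} and the Lipschitz continuity of $\alpha$ give
\[
b_s-\alpha(b_x)b_{xx}=A'(U_s-\alpha_0U_{xx})+O\big((\theta+A'\varrho^{-1/2})A'\varrho^{-3/2}\big).
\]
Consider a cylinder $Q_n$ whose top center has $\varrho\ge\omega/2$, with $n=\lfloor c_1\varrho\rfloor$. The main term varies on it by a factor $1+O(c_1)$. Choose $c_1$ small, then $A'/A$ large, and take $\theta$ small. Then $b$ satisfies all the hypotheses of Proposition \ref{prop:touch} on $Q_n$.

Now suppose that $E$ occurs. Let $s_*$ be the first time at which a minus site $(x,y)$ lies in the region
\[
\{(x,s)\in\cF,\ \ b\le y\le v+d/10\}.
\]
By (2) the origin is such a site at time $t_*$, so $s_*\le t_*$. By (1) and Lemma \ref{lem:excl} we have $\varrho(x,s_*)>\omega$. By Lemma \ref{lem:chart}(ii) the site is far from the top of the region. Just before $s_*$, either this site or one of its neighbors was minus, and hence below $b$. Therefore $y\le b+3$, and $b$ is touched in the cylinder of (3) with top center $(x,\lceil s_*\rceil)$.

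There are at most $L^C$ such cylinders. Proposition \ref{prop:touch} yields \eqref{eq:goal}, and Proposition \ref{prop:rec} is proved. \qed

\section{Proof of Theorem \ref{th:flat}: flatness of level curves}\label{sec:flat}

It suffices to treat a smooth even $a$ with values in $[\frac14,\frac12]$ and a smooth initial datum, with constants independent of both. Indeed, $\theta$-flat functions are equicontinuous, so the general case follows from (F1) and the stability of viscosity solutions. Write $\eps=c_\theta$ and take $t=0$.

\subsection{The area coordinate}
On a subset of positive length of $[Z,Z+r\nu]$ we have $-\partial_\nu u\ge1-2\eps$. By the area formula, the image of this subset under $u(\cdot,0)$ has positive measure. Almost every $\lambda$ is a regular value of the initial datum. Only countably many regular values have a level curve that disappears exactly at time $0$, since the enclosed area is locally strictly monotone in $\lambda$. By (F2), we can therefore choose $P$ in that subset on a curve $\gamma$ that is smooth during $[-8\tau,0]$.

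The curves at nearby levels depend smoothly on $\lambda$. Let $\psi\mathbf n$ be their normal derivative with respect to $\lambda$, where $\mathbf n$ is a unit normal. Since $u$ is $1$-Lipschitz, $|\psi|\ge1$, and we orient $\mathbf n$ so that $\psi\ge1$. Then $\nabla u=\mathbf n/\psi$ on $\gamma$.

Let $l$ denote arclength and $k$ the curvature. Along normal trajectories, the flow, its linearization and the length element satisfy
\[
\gamma_s=a\gamma_{ll},\qquad \psi_s=(a\psi_l)_l+ak^2\psi,\qquad \partial_s(\mathrm dl)=-ak^2\dd l .
\]
So the form $\psi\dd l+a\psi_l\dd s$ is closed. Let $z$ be its primitive on the universal cover of the curve, with $z=0$ at $(P,0)$. In the coordinates $(z,s)\in\R\times[-8\tau,0]$ the flow becomes
\[
\gamma_s=\kappa\gamma_{zz},\qquad \kappa=a\psi^2,\qquad |\gamma_z|=1/\psi\le1 .
\]
There is a unit vector $\be$ orthogonal to $\nu$ with $\gamma_z\cdot\be=-\partial_\nu u$. The function $W=z-\gamma\cdot\be$ then satisfies
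\begin{equation}\label{eq:W}
W_s=\kappa W_{zz},\qquad W_z\ge0,\qquad W_z(0,0)\le2\eps,\qquad \kappa\in[\tfrac14,2]\ \text{ wherever }W_z\le\tfrac12 .
\end{equation}

\subsection{A Harnack inequality}

\begin{lemma}\label{lem:har}
If \eqref{eq:W} holds on $\R\times[-2,0]$ and $\eps$ is small, then $W_z(z,-1)\le C\eps$ for $|z|\le60$.
\end{lemma}

\begin{proof}
On $\{z\le z'\}$, the function $D(z,z',s)=W(z',s)-W(z,s)$ is non-negative and solves
\[
D_s=\kappa(z,s)D_{zz}+\kappa(z',s)D_{z'z'} .
\]
If a test function with spatial gradient at most $1/2$ touches $D$, both coefficients lie in $[\frac14,2]$ at the contact point. So $D$ can be compared with strict barriers of small gradient as though the equation were uniformly parabolic.

Fix $s_1\in[-2,-1]$. Let $\zeta(s)$ move at constant velocity from $(-63,63)$ at time $s_1$ to $(-1,1)/\sqrt2$ at time $0$. On the unit disc centered at $\zeta(s)$, put
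\[
w=1-|(z,z')-\zeta(s)|^2,\qquad B=e^{-\Lambda_2(s-s_1)-\Lambda_1}\big(e^{\Lambda_1w}-1\big).
\]
For coefficients $\kappa,\kappa'\in[\frac14,2]$, the quantity $B_s-\kappa B_{zz}-\kappa'B_{z'z'}$ is at most a positive factor times
\[
-\Lambda_2(1-e^{-\Lambda_1w})+C\Lambda_1-\Lambda_1^2(1-w).
\]
This is negative if $\Lambda_1$, and then $\Lambda_2$, are large absolute constants.

Let $\mu=\min(c,D(-61,61,s_1))$, where $c$ is so small that $\mu B$ has gradient at most $1/2$. Since $W$ is monotone, $D\ge\mu B$ at time $s_1$. The same holds on the boundary of the disc, and hence up to time $0$. At that time the disc is tangent to the diagonal at the origin, where both functions vanish. Differentiating in $z'$ there gives $2\eps\ge c'\mu$. For small $\eps$, we conclude that $D(-61,61,s)\le C\eps$ for all $s\in[-2,-1]$.

Now let $|z_0|\le60$. On the set $|z-z_0|\le1$, $0\le z'-z\le1$, $-2\le s\le-1$, consider
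\[
B'=6(z'-z)-3(z'-z)^2+(z-z_0)^2-1-s .
\]
This is a strict supersolution for coefficients in $[\frac14,2]$. It is non-negative on $z=z'$ and at least $1$ on the rest of the parabolic boundary. Hence $D\le C\eps B'$. Take $z=z_0$ and $s=-1$, and let $z'\downarrow z_0$.
\end{proof}

By parabolic scaling, Lemma \ref{lem:har} gives $W_z\le C\eps$ for $|z|\le60\sqrt{-s}$ and $-4\tau\le s\le0$. Since $|\gamma_z|\le1$, it follows that $|\gamma_z-\be|\le C\sqrt\eps$ there.

The components of $\gamma-z\be$ solve the linear equation in \eqref{eq:W}, which is uniformly parabolic on this set. A barrier of the form \eqref{eq:bar1} (with a larger multiple of the time variable), or a quadratic one, turns the Lipschitz bound in $z$ into a H\"older bound in time on each dyadic time interval. Summing over these intervals, we find that $\gamma-z\be$ is $C\sqrt\eps$-Lipschitz for the metric $|z-z'|+\sqrt{|s-s'|}$ on $|z|\le30\sqrt{-s}$.

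The horizontal component of $\be$ is at least $1/\sqrt2$ in absolute value. So this part of $\gamma-P$ contains the graph of a $C\sqrt\eps$-flat function over $|x|\le12\sqrt{-s}$. It remains to choose $\eps$ with $C\sqrt\eps\le\theta$. \qed

\section{Proof of Theorem \ref{th:zr}: the zero-range estimate}\label{sec:zrproof}

Let $K=n^{1/1000}$, so that $M\le K\sqrt n$. An event is called \emph{typical} if its probability is at least $1-e^{-n^c}$. An intersection of polynomially many typical events is typical. Write $w_x=h_x-V(x-\frac12,\cdot)$ and $q_i=q(i,t)$.

\subsection{Stationary processes}
For $p\in\mathcal P=n^{-1}\Z\cap[-3,3]$, let $h^p,\eta^p$ be the process of Section \ref{sec:zr} with $q\equiv p$. Its gradients are stationary, since the product geometric law is reversible. We run all the processes with the same clocks and marks, and couple their initial gradients monotonically. The maps $\sg(\eta)$ and $\eta-\sg(\eta)$ are non-decreasing on $\Z$, so the order of gradients is preserved. In particular $|\eta_i|\le\eta^p_i$ for $p=2$. Also $\eta^{-p}=-\eta^p$.

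The following two properties are typical, simultaneously for all $p\in\mathcal P$ and all times up to $n^2$.
\begin{itemize}
\item[(S1)] For every interval $I$ of bonds,
\[
\Big|\sum_I(\eta_i^p-p)\Big|+\Big|\sum_I(\sg\eta^p_i-j(p))\Big|\le K\sqrt{|I|}.
\]
In particular $|\eta^p_i|\le2K$ and $|\eta_i|\le2K$.
\item[(S2)] In every time interval of length $K^3$, each bond $1\le i\le n-1$ has a clock ring at which $\eta_i^p=0$.
\end{itemize}
At a fixed time, (S1) is Bernstein's inequality. It extends to all times because the total jump rate is at most $n$. For (S2), note that $|\eta_i^p|$ decreases at rate $1$ when it is non-zero, and increases at rate at most $1$. From any value up to $2K$, the required ring thus occurs within time $CK^2$ with probability at least $1/4$. There are $K/C$ such attempts in time $K^3$.

Let $S$ be the first time at which $\max|w_x|>M$, or (S1) or (S2) is violated.

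\subsection{Local ordering}

\begin{lemma}\label{lem:order}
Let $n^{-0.3}\le\delta\le1$, $J=\lceil10M/\delta\rceil$ and $p\in\mathcal P$. Suppose that $q\le p-\delta$ at all points of its domain with $|x-i_0|\le3K^7J$ and $t_0-K^7J^2\le t\le t_0$. Then
\[
\PP\big(t_0<S,\ \eta_{i_0}(t_0)>\eta^p_{i_0}(t_0)\big)\le n^Ce^{-K}.
\]
The symmetric statement holds when $q\ge p+\delta$.
\end{lemma}

\begin{proof}
Let $D=h-h^p$, $\zeta_i=\eta_i-\eta_i^p$ and $m_i=s_i-s_i^p$. The two moves at bond $i$ are $D_i\to D_i+m_i$ and $D_{i+1}\to D_{i+1}-m_i$. For $1\le i\le n-1$, the number $m_i$ lies between $0$ and $\zeta_i$. Before time $S$, sites $x<y$ in the window of the hypothesis satisfy
\begin{equation}\label{eq:far}
D_y-D_x\le2M-\delta(y-x)+K\sqrt{y-x}\le-M\qquad\text{if }y-x\ge J .
\end{equation}

Put $\gamma=1/(K^6J)$ and $\chi_x=e^{-\gamma|x-i_0|}$. Let $Y_i$ count the times at which $\zeta_i^+$ decreases, and define
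\[
F=\sum_{x<y\le x+J}\chi_x(D_y-D_x)^+,\qquad \cN=\sum_i\chi_i\zeta_i^+,\qquad Y=\sum_i\chi_iY_i .
\]
Note that $F\le CJ^2\cN$. We claim that before time $S$, in the time window of the hypothesis,
\begin{equation}\label{eq:drift}
\text{the drift of }F+\cN+\tfrac12Y\text{ is at most }C\gamma J\cN+n^Ce^{-K}.
\end{equation}

Bonds with $|i-i_0|>K^7J$ account for the last term. A reservoir closer than that has $m_i\le0$. It can only raise $D_1$ or lower $D_n$, and this increases neither $F$ nor $\cN+\frac12Y$.

For each remaining bond $i$, add the increments of $F$ under its two moves. By \eqref{eq:far}, the restriction $y\le x+J$ plays no role in this computation. There are three kinds of terms.
\begin{itemize}
\item For $x<i$, the pairs $(x,i)$ and $(x,i+1)$ together contribute at most $0$. This is convexity: $D_i+m_i$ and $D_{i+1}-m_i$ lie between $D_i$ and $D_{i+1}$ and have the same sum.
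\item For $y>i+1$, the same argument applies to $(i,y)$ and $(i+1,y)$, up to the difference between the two weights. The contribution is at most
\[
2\gamma\chi_i\big|(D_y-D_{i+1})^+-(D_y-D_i)^+\big|.
\]
The sequence $i\mapsto(D_y-D_i)^+$ is non-negative and vanishes at $i=y$. Its variation on $[y-J,y]$ is therefore at most twice its total decrease, hence at most $2\sum_{y-J\le i<y}\zeta_i^+$. Summing over $i$ and $y$ gives at most $C\gamma J\cN$.
\item The pair $(i,i+1)$ contributes $-2\chi_im_i^+$, that is, $-\chi_im_i^+$ to the drift.
\end{itemize}
If $m_i>0$, bond $i$ adds at most $\chi_i(2\gamma m_i+\frac12)\le\chi_im_i$ to the drift of $\cN+\frac12Y$. If $m_i<0$, any increase of $Y$ comes with at least as large a decrease of $\cN$. This proves \eqref{eq:drift}.

Let $t_1=(t_0-K^7J^2)^+$, $t_2=\min(t_0,S)$ and $\pi(t)=\exp((t-t_0)/(K^6J^2))$. We work on $\{S>t_1\}$. At time $t_1$ we have $\pi(F+\cN)\le n^Ce^{-K}$. Indeed, either $\pi(t_1)=e^{-K}$, or $t_1=0$ and $\zeta\le0$ in the window. Thus \eqref{eq:drift} gives
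\[
\EE\Big[\pi(t_2)\cN(t_2)+\frac12\int_{t_1}^{t_2}\pi\dd Y\Big]\le CK^{-6}\,\EE\int_{t_1}^{t_2}\pi\cN\dd t+n^Ce^{-K}.
\]
By (S2), if $\zeta_i(t)>0$, then either $\zeta_i^+$ decreases within time $K^3$ and no later than $t_2$, or $t\ge t_2-K^3$ and $\zeta_i(t_2)>0$. Since $\zeta_i\le4K$, it follows that
\[
\int_{t_1}^{t_2}\pi\cN\dd t\le4K^4\Big(\int_{t_1}^{t_2}\pi\dd Y+\pi(t_2)\cN(t_2)\Big).
\]
Hence $\EE[\pi(t_2)\cN(t_2)]\le n^Ce^{-K}$. On the event in the statement, $\pi(t_2)\cN(t_2)\ge1$.
\end{proof}

\subsection{Consequences at a fixed time}
Fix $t$ and set
\[
\delta_i=n^{-0.3}+K^{10}\big(\sqrt n\,|q_x(i,t)|\big)^{1/2}\le\bar\delta:=2K^{10}n^{-1/4}.
\]
On the window of Lemma \ref{lem:order} around $(i,t)$ with $\delta=\delta_i$, the function $q$ varies by at most $CK^{-12}\delta_i+CK^{16}/(n\delta_i^2)=o(\delta_i)$. So it is typical that either $t\ge S$ or, for all $i$ and all $p,p'\in\mathcal P$,
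\begin{equation}\label{eq:sandw}
\eta_i^{p'}\le\eta_i\le\eta_i^p\qquad\text{whenever }p'\le q_i-2\delta_i\text{ and }p\ge q_i+2\delta_i .
\end{equation}
For $1\le i\le n-1$ define
\[
\mathsf J_i=s_i-j(q_i),\qquad \Psi_i=\mathsf J_i-j'(q_i)(\eta_i-q_i),\qquad \Gamma_i=|s_i|-\mathsf J_i(\eta_i-q_i),
\]
and put $\mathsf J_0=\mathsf J_n=0$. From \eqref{eq:sandw} and (S1), every interval $I$ with $|I|\le\sqrt n$ satisfies
\begin{equation}\label{eq:block}
\Big|\sum_I(\eta_i-q_i)\Big|+\Big|\sum_I\mathsf J_i\Big|\le C\bar\delta\sqrt n .
\end{equation}

The nonlinear part of the current is $\Psi_i$, while $\Gamma_i$ will appear in the drift of $w^2$. Expanding the definitions shows that
\[
\Gamma_i=\sg(q_i)(1+|q_i|)\Psi_i\qquad\text{if }q_i\ne0\text{ and }q_i\eta_i\ge0 .
\]
Let $\vartheta$ be a smooth odd function equal to $\sg$ outside $[-1,1]$, and put $\kappa(q)=\vartheta(n^{0.3}q)/(1+|q|)$. By \eqref{eq:sandw} and $\eta^0\equiv0$, we have $\Psi_i=\kappa(q_i)\Gamma_i$ outside the set $\mathcal B=\{i:|q_i|\le2\delta_i\}$.

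Cut $[0,n]$ into $O(n^{0.1})$ intervals of length at most $n^{0.9}/2$. On each of them, either $|q_x|\le n^{-1.1}$ throughout, or $q_x$ has constant sign and $|q_x|\ge n^{-1.1}/2$. In the first case $\delta_i\le2K^{10}n^{-0.3}$, and $\kappa(q)$ has variation at most $Cn^{0.1}$ on the interval. In the second case the interval contains at most $C\bar\delta n^{1.1}$ points of $\mathcal B$, and $\kappa(q)$ has variation at most $C$. Therefore
\begin{equation}\label{eq:kap}
\sum_{\mathcal B}\delta_i^2\le CK^{30}n^{0.45},\qquad \int_0^n|\partial_x\kappa(q)|\dd x\le Cn^{0.2}.
\end{equation}
We also have $|\partial_x^2\kappa(q)|\le Cn^{-1.4}$ and $|\partial_t\kappa(q)|\le Cn^{-1.7}$.

For $i\in\mathcal B$, let $p\in[4\delta_i,8\delta_i)$ be such that $np$ is a power of $2$. Then $|\eta_i|\le\eta_i^p$ by \eqref{eq:sandw}, and so
\[
|\Psi_i|+|\Gamma_i|\le C\big[(\eta_i^p-1)^++p\,\eta_i^p+p^2\big].
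\]
For each of the $O(\log n)$ values of $p$, the brackets are independent, and their exponentials have mean at most $e^{Cp^2}$. By Markov's inequality and \eqref{eq:kap}, typically either $t\ge S$ or
\begin{equation}\label{eq:bad}
\sum_i|\Psi_i-\kappa(q_i)\Gamma_i|\le Cn^{0.48}.
\end{equation}

By Fubini's theorem, the set of times $t<\min(S,n^2)$ at which \eqref{eq:block} or \eqref{eq:bad} fails typically has measure at most $e^{-n^c}$. All integrands below are polynomially bounded before time $S$, so these times can be ignored.

\subsection{Duhamel's formula}
Taylor's formula gives $w_{i+1}-w_i=\eta_i-q_i+O(n^{-2})$. It also shows that the drift of $w_x$ is
\begin{equation}\label{eq:dw}
\tfrac12(\mathsf J_x-\mathsf J_{x-1})+O(\eps_0M/n^2).
\end{equation}
Fix a site $x_0$ and an integer $t_0\le n^2$. Put $\alpha_0=\alpha(q(x_0,t_0))$ and $r=r(t)=(t_0-t+n^{1.2})^{1/2}$. Let $G(\cdot,t)$ be the Neumann heat kernel of $\alpha_0\partial_x^2$ on $[0,n]$, started from $x_0-\frac12$ and evaluated at time $r^2$. The method of images gives
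\[
|\partial_x^kG|\le Cr^{-1-k}e^{-|x-x_0|/r}\qquad(k\le4).
\]
Write $G_x=G(x-\frac12,t)$ and $f_i=G_{i+1}-G_i$. By reflection, $f_0=f_n=0$. Also $\sum G_x=1+o(1)$.

Use \eqref{eq:dw}, substitute $\frac12\mathsf J_i=\alpha(q_i)(\eta_i-q_i)+\frac12\Psi_i$, and sum by parts twice. The drift of $\sum G_xw_x$ is found to be
\[
-\frac12\sum_if_i\Psi_i+\sum_xw_x\big[\partial_tG_x+\alpha(q_x)f_x-\alpha(q_{x-1})f_{x-1}\big]+O(\eps_0M/n^2),
\]
where in this display $q_x$ means $q(x,t)$. We have $|\alpha(q_i)-\alpha_0|\le C\eps_0(|i-x_0|/n+r^2/n^2)$. So the bracket has $\ell^1$ norm at most $C\eps_0/(nr)+Cr^{-4}$, whose time integral is at most $C\eps_0$. On $\{t_0<S\}$ we obtain
\begin{equation}\label{eq:duh}
\sum_xG_xw_x\Big|_{t=0}^{t=t_0}=\cM-\frac12\int_0^{t_0}\sum_if_i\Psi_i\dd t+O(\eps_0M).
\end{equation}
Here $\cM$ is the terminal value of a martingale with jumps at most $1$ and bracket at most $C\int r^{-1}\dd t\le Cn$. By Freedman's inequality \cite{Fre}, $|\cM|\le M/10$ except with probability $2e^{-cM^2/n}$.

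\begin{lemma}\label{lem:BG}
Typically, either $t_0\ge S$ or $\big|\int_0^{t_0}\sum_if_i\Psi_i\dd t\big|\le n^{0.49}$.
\end{lemma}

\begin{proof}
Let $\psi_i=f_i\kappa(q_i)$. Since $|f_i|\le Cr^{-2}$ and $\int r^{-2}\dd t\le C\log n$, the bound \eqref{eq:bad} allows us to replace $f_i\Psi_i$ by $\psi_i\Gamma_i$, at a cost $O(n^{0.48}\log n)$. Write $\nabla$ for the discrete gradient. The bounds on $G$ and $\kappa(q)$ give
\[
\|\psi\|_1\le\frac Cr,\qquad \|\psi\|_\infty+\|\nabla\psi\|_1+\sqrt n\,\|\nabla^2\psi\|_1\le\frac{Cn^{0.2}}{r^2},\qquad \int_0^{t_0}\|\partial_t\psi\|_1\dd t\le Cn^{-0.6}.
\]
For $2\le x\le n-1$, the height $h_x$ jumps by $\pm1$ at total rate $\frac12(|s_x|+|s_{x-1}|)$. So \eqref{eq:dw} and a summation by parts show that, before time $S$, the drift of $\sum\psi_xw_x^2$ is
\[
\sum_i\psi_i\Gamma_i-\sum_i(\psi_{i+1}-\psi_i)w_{i+1}\mathsf J_i+O\Big(M^2\|\partial_t\psi\|_1+\frac{M^2}{n^2}\|\psi\|_1+\|\nabla\psi\|_1+\|\psi\|_\infty\Big).
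\]
The time integral of the error term is $O(K^2n^{0.4})$, and so are the initial and final values of $\sum\psi_xw_x^2$. The associated martingale, stopped at $S$, has jumps at most $1$ and bracket at most $CM^2\int r^{-3}\dd t\le CK^2n^{0.4}$. It is therefore typically smaller than $n^{0.3}$.

It remains to bound the second sum. Split it into blocks of length about $\sqrt n$, and sum by parts in each block using \eqref{eq:block}. On a block, the maximum and the variation of $w$ are at most $CKM$. So the sum is at most
\[
CKM\bar\delta\big(\|\nabla\psi\|_1+\sqrt n\,\|\nabla^2\psi\|_1\big)\le CK^{12}n^{0.45}r^{-2},
\]
and its time integral is $o(n^{0.48})$.
\end{proof}

By Bernstein's inequality, $\max|w_x(0)|\le M/10$ except with probability $2ne^{-cM^2/n}$. By \eqref{eq:block} at time $t_0$, the average $\sum G_xw_x$ differs from $w_{x_0}$ by $O(\bar\delta n^{0.6})+o(M)=o(M)$. If $\eps_0$ is small, \eqref{eq:duh} and Lemma \ref{lem:BG} now give $|w_{x_0}(t_0)|\le M/2$ on $\{t_0<S\}$.

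A union bound makes this hold for all $x_0$ and all integers $t_0\le n^2$, outside an event of the probability claimed in the theorem. Typically no $w_x$ changes by more than $K$ in a unit of time. By induction on $t_0$, we conclude that $S>n^2$. \qed

\section{Proofs of Corollary \ref{cor} and Theorem \ref{th:opt}}\label{sec:last}

\subsection{Proof of Corollary \ref{cor}: droplets}
Apply Theorem \ref{th:main} to the solution $Lu(X/L,t/L^2)$, with $T=16L^2$. This gives \eqref{eq:sand} for $t\le16$. Since $a\ge1/4$, comparison with a shrinking circle of radius $2$ gives $u(\cdot,t)\ge1/2$ for $t\ge16$. All three sets in \eqref{eq:sand} are then empty.

For the remaining claims we use (F2) for smooth approximations of $a$, and pass to the limit by (F1). If a smooth Jordan curve in $\{u_0<-\delta\}$ encloses area $S$, then $\min u(\cdot,t)<-\delta$ for $t<S/2$. This gives the lower bound in \eqref{eq:life}. The compact set $\{u_0\le\delta\}$ is enclosed by finitely many smooth Jordan curves with disjoint interiors, all lying in $\{\delta<u_0<2\delta\}$. Once they have disappeared, $u>\delta$ everywhere. This gives the upper bound.

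In case (i), fix $\eps>0$. The interior and exterior Riemann maps provide two smooth Jordan curves, one inside $\DD$ and one surrounding $\overline\DD$, whose enclosed areas differ by less than $\eps$. For small $\delta$, the set $\{|u_0|\le2\delta\}$ lies between them. The area between their evolutions never increases. Hence $\{|u(\cdot,t)|\le\delta\}$ has area at most $\eps$ for all $t$, and both bounds in \eqref{eq:life} are within $\eps$ of $\Area(\DD)$.

In case (ii), move $\partial\DD$ for times $\pm C(\DD)\delta$ along a smooth vector field transversal to it. This gives two Jordan curves with $\{|u_0|\le2\delta\}$ between them, whose enclosed areas are $\Area(\DD)+O(\delta)$. Now apply \eqref{eq:life}. \qed

\subsection{Proof of Theorem \ref{th:opt}: optimality}
Use the coordinates $m=x-y$ and $k=x+y$. Let $H$ be a path with increments $\pm1$ and $H(0)$ odd, and let the minus sites be those with $k<H(m)$. The dynamics then flips each corner of $H$ at rate $1/2$. The drift of $H$ is $\frac12\Delta H$, where $\Delta$ is the discrete Laplacian. Let $P_t=e^{t\Delta/2}$, with kernel $p_t$. Then
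\[
\cM=H(0,T)-(P_TH(\cdot,0))(0)
\]
is the terminal value of a martingale with jumps at most $2$ and bracket
\[
\langle\cM\rangle=2\int_0^T\sum_mp_{T-t}(m)^2\,\mathbf 1_{\{H(\cdot,t)\text{ has a corner at }m\}}\dd t\le C\sqrt T .
\]

Independent symmetric increments form a stationary law. Under this law, $\langle\cM\rangle\ge c\sqrt T$ except with probability $Ce^{-c\sqrt T}$, as one sees by counting the corners in $|m|\le\sqrt T$ at times $t\le T/2$. By Fubini's theorem we can fix a deterministic initial path with the same property.

Let $\gamma=\lambda T^{-1/4}$, with $\lambda=\eps\sqrt{\log T}$. The compensator in the exponential martingale of $\gamma\cM$ lies between $c\gamma^2\langle\cM\rangle$ and $C\gamma^2\langle\cM\rangle$. Hence
\[
\EE e^{2\gamma\cM}\le e^{C\lambda^2},\qquad \EE e^{\gamma\cM}\ge\tfrac12e^{c\lambda^2},
\]
where in the second bound the exceptional event is handled by the Cauchy--Schwarz inequality. For a small absolute $\eps$, the Paley--Zygmund inequality yields
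\begin{equation}\label{eq:PZ}
\PP\big(\cM\ge cT^{1/4}\sqrt{\log T}\big)\ge T^{-1/20}.
\end{equation}

Let $\varphi$ solve $\varphi_t=\frac12\varphi_{mm}$, starting from the linear interpolation of $H(\cdot,0)$. Since this datum is $1$-Lipschitz, the central limit theorem in Wasserstein distance gives $|\varphi(\cdot,t)-P_tH(\cdot,0)|\le C$. After a translation we may assume $|\varphi(0,T)|\le2$. The function $\frac12(k-\varphi(m,t))$ is $1$-Lipschitz in $(x,y)$ and solves \eqref{eq:LS}.

Let $D=\lceil T^{0.3}\rceil$. Take the configuration whose interfaces are the paths $H+2iD$, for $0\le i\le T^{0.1}$, with minus spins below the lowest one. Let $\Phi$ be the distance to the set of points $iD$, truncated at $D$, with signs that alternate and are negative on $(-\infty,0)$. Then $u=\Phi(\frac12(k-\varphi))$ is an admissible solution.

Run one corner-flip process from each path. Let the $i$-th use the clocks and coins of the spin dynamics in the space-time region $|k-\varphi-2iD|<D$, and independent ones elsewhere. These processes are independent. By Freedman's inequality and a union bound, with probability tending to one each stays within $D/2$ of $\varphi+2iD$ for $|m|\le T^2$ and $t\le T$. By \eqref{eq:speed}, they then describe the spin dynamics in $|X|\le\sqrt T$, again with probability tending to one.

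By \eqref{eq:PZ} and independence, with probability tending to one some path with even index $i$ lies at least $cT^{1/4}\sqrt{\log T}$ above $\varphi+2iD$ at $m=0$ and time $T$. The site just below it is minus, and there $u\ge\frac c3T^{1/4}\sqrt{\log T}$. \qed

\end{document}
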